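\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\udim}{\overline{\dim}_M}
\newcommand{\ldim}{\underline{\dim}_M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
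\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dfc}{def}

\begin{document}

\title{The dimension functions of holomorphic motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the functions that arise as the Hausdorff dimension of a set under a holomorphic motion: Astala's distortion inequality is the only restriction. More generally, we determine exactly how the Hausdorff, packing, lower Minkowski and upper Minkowski dimensions can vary together, over any simply connected complex manifold. We also prove that the reciprocal of the Assouad dimension is inf-harmonic. The converse of this holds when the dimension is bounded away from $2$, but fails in general.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Throughout, $\DD$ is the open unit disk and $X$ is a connected complex manifold with a base point $\lambda_0$. The principal case is $X=\DD$, $\lambda_0=0$, where ``pluriharmonic'' just means ``harmonic''. We agree that $1/0=\infty$.

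\begin{definition}
A \emph{holomorphic motion} over $X$ of a non-empty set $E\subset\CC$ is a family of injections $f_\lambda:E\to\CC$ $(\lambda\in X)$ such that $f_{\lambda_0}$ is the identity and $\lambda\mapsto f_\lambda(z)$ is holomorphic for every $z\in E$. We put $E_\lambda:=f_\lambda(E)$.
\end{definition}

This notion comes from the work of Ma\~n\'e, Sad and Sullivan \cite{MSS83} in complex dynamics. Our subject is the dependence of the dimension of $E_\lambda$ on $\lambda$. It is best expressed through the reciprocals of the Hausdorff, packing, lower Minkowski, upper Minkowski and Assouad dimensions:
\begin{gather*}
u_H(\lambda):=\frac1{\dim_HE_\lambda},\qquad
u_P(\lambda):=\frac1{\dim_PE_\lambda},\\
u_L(\lambda):=\frac1{\ldim E_\lambda},\qquad
u_M(\lambda):=\frac1{\udim E_\lambda},\qquad
u_A(\lambda):=\frac1{\dim_AE_\lambda}.
\end{gather*}
These take values in $[1/2,\infty]$. The functions $u_L,u_M$ are considered only for bounded $E$. The next definition is adapted from \cite{FRY23}.

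\begin{definition}
A function $u:X\to[0,\infty]$ is \emph{inf-harmonic} if it is the pointwise infimum of a family of pluriharmonic functions. The family may be empty, in which case $u\equiv\infty$.
\end{definition}

For $X=\DD$, Fuhrer, Ransford and Younsi \cite{FRY23} proved that $u_P$ and $u_M$ are inf-harmonic, and that every inf-harmonic function $u\ge1/2$ occurs as $u_P$. For the Hausdorff dimension they showed that $u_H-1/2$ is a supremum of inf-harmonic functions. They left open the characterization of $u_H$, and asked whether it too is inf-harmonic. Ransford and Younsi \cite{RY26} have recently shown that it need not be, by an example with $u_H=u_L=3+\max\{|\Re\lambda|,|\Im\lambda|\}$.

Our first theorem supplies the characterization. Let $c_X(\lambda,\zeta)$ denote the Carath\'eodory pseudodistance, that is, the supremum of $\log\frac{1+|\psi(\lambda)|}{1-|\psi(\lambda)|}$ over all holomorphic $\psi:X\to\DD$ with $\psi(\zeta)=0$. On $\DD$ it is the hyperbolic distance.

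\begin{theorem}\label{T:Hausdorff}
Let $X$ be simply connected and let $u:X\to[1/2,\infty]$. The following are equivalent:
\begin{enumerate}[\normalfont(i)]
\item $u=u_H$ for some holomorphic motion over $X$;
\item $u=u_L$ for some holomorphic motion over $X$ of a bounded set;
\item $u=u_H=u_L$ for some holomorphic motion over $X$ of a compact set;
\item $u(\lambda)-\frac12\le e^{c_X(\lambda,\zeta)}\bigl(u(\zeta)-\frac12\bigr)$ for all $\lambda,\zeta\in X$.
\end{enumerate}
\end{theorem}

For $X=\DD$, the implication (i)$\Rightarrow$(iv) is Astala's theorem \cite{As94}, and distortion bounds for the lower Minkowski dimension were obtained by Chrontsios Garitsis and Tyson \cite{CT26}. The point of the theorem is that nothing more is true. For instance, the Hausdorff dimension can be as irregular as any Lipschitz function.

\begin{corollary}
If $\psi:\DD\to\RR$ satisfies $|\psi(\lambda)-\psi(\zeta)|\le2|\lambda-\zeta|$, then there is a holomorphic motion of a compact set with $\dim_HE_\lambda=2/(1+e^{\psi(\lambda)})$.
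\end{corollary}

\begin{proof}
Since $c_\DD(\lambda,\zeta)\ge2|\lambda-\zeta|$, the function $u=(1+e^\psi)/2$ satisfies (iv).
\end{proof}

A new restriction does appear when several dimensions are considered together. To state it, we need one more definition.

\begin{definition}
For $u,v:X\to[0,\infty]$, we write $u\succeq v$ if $u$ is the supremum of a non-empty family of inf-harmonic functions, each of which is at least $v$.
\end{definition}

In this notation, \cite[Theorem~1.6]{FRY23} says that $u_H\succeq1/2$. We shall replace the constant $1/2$ by the function $u_P$.

\begin{theorem}\label{T:necessary}
Consider a holomorphic motion of a set $E$ over $X$.
\begin{enumerate}[\normalfont(i)]
\item The function $u_P$ is inf-harmonic, and $u_H\succeq u_P$.
\item If $E$ is bounded, then $u_M$ is inf-harmonic, and $u_L\succeq u_M$.
\end{enumerate}
\end{theorem}

Together with the obvious inequalities, these conditions are sufficient.

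\begin{theorem}\label{T:converse}
Let $X$ be simply connected and let $v_H,v_P,v_L,v_M$ be functions from $X$ to $[1/2,\infty]$. There is a holomorphic motion over $X$ of a compact set with $(u_H,u_P,u_L,u_M)=(v_H,v_P,v_L,v_M)$ if and only if $v_P,v_M$ are inf-harmonic and
\begin{equation}\label{E:conditions}
v_H\succeq v_P,\qquad v_L\succeq v_M,\qquad v_H\ge v_L,\qquad v_P\ge v_M.
\end{equation}
\end{theorem}

In particular, every inf-harmonic function $v\ge1/2$ occurs as $u_M$, a case listed as open in \cite[\S1]{MY26}. Prescribing the four dimensions of a single fixed set was studied by Spear \cite{Sp98}.

The relation $u_H\succeq u_P$ does not follow from $u_H\ge u_P$ and the separate conditions on the two functions. For example, over $\DD$ each of $u_H=1+|\lambda|$ and $u_P=1$ is possible, but the next corollary forbids the pair.

\begin{corollary}
If $u_P$ is pluriharmonic, then $\dim_HE_\lambda=\dim_PE_\lambda$ holds either for all $\lambda$ or for none.
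\end{corollary}

\begin{proof}
Suppose that equality holds at $\zeta$, and let $\lambda\in X$. By Theorem~\ref{T:necessary} and Lemma~\ref{L:twopoint} below, there is a pluriharmonic $h\ge u_P$ with $h(\zeta)=u_P(\zeta)$ and $h(\lambda)\ge u_H(\lambda)$. The minimum principle gives $h=u_P$.
\end{proof}

We turn to the Assouad dimension. Menssen and Younsi \cite{MY26} proved that the reciprocal of the quasi-Assouad dimension is inf-harmonic on $\DD$, and asked whether the same is true of $u_A$. It is.

\begin{theorem}\label{T:Assouad}
\begin{enumerate}[\normalfont(i)]
\item For every holomorphic motion over $X$, the function $u_A$ is inf-harmonic.
\item Let $X$ be simply connected and let $v_A$ be inf-harmonic with $\inf_Xv_A>1/2$. Then $u_A=v_A$ for some holomorphic motion of a compact set. At the same time, $(u_H,u_P,u_L,u_M)$ may be any quadruple allowed by Theorem~\ref{T:converse} with $v_M\ge v_A$.
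\end{enumerate}
\end{theorem}

One would expect part (ii) to hold for all inf-harmonic $v_A\ge1/2$. This is false. The Assouad dimension obeys Astala's inequality \cite{CT23}, but for thin sets it obeys a stronger one.

\begin{theorem}\label{T:strict}
Let $E\subset\CC$ with $0<\dim_AE<1$. There are constants $c>0$ and $K_0>1$ such that, if $K\ge K_0$ and $f:\CC\to\CC$ is a $K$-quasiconformal homeomorphism, then
\[
\frac1{\dim_Af(E)}\le(1-c)K\Bigl(\frac1{\dim_AE}-\frac12\Bigr).
\]
\end{theorem}

For subsets of a line, improvements of Astala's bounds are known; see \cite{Sm10,NP24}. No such symmetry is assumed here.

\begin{corollary}\label{C:strict}
No holomorphic motion over $\DD$ has $u_A(\lambda)=\frac12+\Re\frac{1+\lambda}{1-\lambda}$ for all $\lambda\in\DD$.
\end{corollary}

\begin{proof}
We would have $\dim_AE=2/3$. For $0<k<1$, Slodkowski's theorem \cite{Sl91} extends $f_k$ to a $K$-quasiconformal homeomorphism of $\CC$ with $K=(1+k)/(1-k)$. As $u_A(k)=K+1/2$, this contradicts Theorem~\ref{T:strict} when $k$ is close to~$1$.
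\end{proof}

Here is the plan of the paper. In \S\ref{S:dimension} we express the dimensions in terms of finite subsets. Sections~\ref{S:motions} and~\ref{S:inf} contain what we need about holomorphic motions and inf-harmonic functions. The theorems are proved in \S\S\ref{S:necessary}--\ref{S:strict}. Slodkowski's theorem, which is unavailable for general $X$, is used only in Corollary~\ref{C:strict}. We end in \S\ref{S:open} with an open problem.

\section{Notions of dimension}\label{S:dimension}

\subsection{Background}
Our references are \cite{BP17,Fr21}. We write $D(z,r)$ for the open disk, and $N_r(E)$ for the least number of sets of diameter at most $r$ that cover $E$. For bounded $E$, the numbers $\ldim E$ and $\udim E$ are the lower and upper limits of $\log N_r(E)/\log(1/r)$ as $r\to0$. The Assouad dimension is the infimum of those $s>0$ for which there is a constant $C$ with
\[
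N_r(E\cap B)\le C(R/r)^s\qquad(\diam B\le R,\ 0<r\le R).
\]
It is finitely stable, while the Hausdorff and packing dimensions are countably stable. We also use Tricot's formula \cite[Theorem~2.7.1]{BP17}:
\begin{equation}\label{E:Tricot}
\dim_PE=\inf_{\cC}\sup_{B\in\cC}\udim B,
\end{equation}
where $\cC$ runs over the countable covers of $E$ by bounded subsets of $E$.

\subsection{Minkowski and Assouad dimensions}
Let $F\subset\CC$ be finite with $\#F\ge2$. For $z\in F$ put $\delta_F(z):=\dist(z,F\setminus\{z\})$, and let $\sep F:=\min_F\delta_F$. Define
\[
S(F):=\log\frac1{\sep F},\qquad G(F):=\frac1{\#F}\sum_{z\in F}\log\frac1{\delta_F(z)},
\]
together with the scale-invariant, non-negative quantities
\[
S^*(F):=S(F)+\log\diam F,\qquad G^*(F):=G(F)+\log\diam F.
\]
Let $G_n(E)$ be the infimum of $G(F)$ over the $n$-point subsets $F$ of $E$, with $\inf\emptyset=\infty$. Define $G_n^*(E)$, $S_n(E)$ and $S_n^*(E)$ likewise.

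\begin{proposition}\label{P:finite}
For $E\subset\CC$, assumed bounded in the first two formulas,
\begin{gather*}
\frac1{\udim E}=\liminf_{n\to\infty}\frac{G_n(E)}{\log n},\qquad
\frac1{\ldim E}=\limsup_{n\to\infty}\frac{G_n(E)}{\log n},\\
\frac1{\dim_AE}=\liminf_{n\to\infty}\frac{G^*_n(E)}{\log n}.
\end{gather*}
The same formulas hold with $S$ in place of $G$.
\end{proposition}

\begin{proof}
We may suppose that $E$ is infinite. We treat $S$ first. The Minkowski dimensions may be computed with $N_r(E)$ replaced by the largest size $P(r)$ of a subset of $E$ whose mutual distances exceed $r$. Now $P(r)\ge n$ if and only if $S_n(E)<\log(1/r)$, and the first two formulas follow by inverting this relation. Likewise, $\dim_AE$ is the infimum of those $s$ for which there is a $C$ with $\#F\le C(\diam F/\sep F)^s$ for all finite $F\subset E$. This says that $\log n-sS_n^*(E)$ is bounded above, and gives the third formula.

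Clearly $G\le S$. For the other direction, let $n>k\ge2$, and let $F$ have $n$ points and diameter at most $1$. The numbers $\log(1/\delta_F(z))$ are non-negative with mean $G(F)$, so at least $n/k$ of them are at most $\frac k{k-1}G(F)$. Hence $F$ has a subset $F'$ with $\lceil n/k\rceil$ points and $S^*(F')\le S(F')\le\frac k{k-1}G(F)$. Rescaling $F$ to diameter $1$, we get $S^*_{\lceil n/k\rceil}(E)\le\frac k{k-1}G^*_n(E)$. If $E$ is bounded, we may assume that $\diam E\le1$, and then $S_{\lceil n/k\rceil}(E)\le\frac k{k-1}G_n(E)$. As $\lceil n/k\rceil$ takes every large integer value, it remains to let $n\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{Hausdorff dimension}
There is no such formula for the Hausdorff dimension. The following comparison takes its place.

\begin{proposition}\label{P:Hausdorff}
Let $g:E\to\CC$ be injective and uniformly continuous. Suppose that, for some constant $C$ and all $x,y,z\in E$,
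\begin{equation}\label{E:weakqs}
|x-y|\le10|x-z|\ \Longrightarrow\ |g(x)-g(y)|\le C|g(x)-g(z)|.
\end{equation}
If $s>\dim_HE$ and $0<t<\dim_Hg(E)$, then there are finite sets $F_j\subset E$ with $\#F_j\to\infty$ and
\[
\liminf_{j\to\infty}\frac{G(F_j)}{\log\#F_j}\ge\frac1s,\qquad
\limsup_{j\to\infty}\frac{G(g(F_j))}{\log\#F_j}\le\frac1t.
\]
\end{proposition}

\begin{proof}
Let $\epsilon>0$. Cover $E$ by countably many subsets $B_i$ of diameter at most $\epsilon$ with $\sum_i(\diam B_i)^s\le1$. Discard those with fewer than two points. In each of the others, choose $x_i,y_i$ with $r_i:=|x_i-y_i|\ge\frac12\diam B_i$. By the $5r$-covering lemma, there is a set $I$ of indices such that the disks $\overline D(x_i,2r_i)$, $i\in I$, are disjoint, while the disks $\overline D(x_i,10r_i)$, $i\in I$, cover all but countably many points of $E$.

Put $\rho_i:=|g(x_i)-g(y_i)|$. By \eqref{E:weakqs}, the set $g(E\cap\overline D(x_i,10r_i))$ has diameter at most $2C\rho_i$. Also $\sup_i\rho_i\to0$ as $\epsilon\to0$. Since $t<\dim_Hg(E)$, for small $\epsilon$ we have $\sum_{i\in I}\rho_i^t>2>\sum_{m\ge1}m^{-2}$. So, for some $m\ge1$, at least $n:=\lceil e^{mt}/m^2\rceil$ indices $i\in I$ satisfy $e^{-m-1}<\rho_i\le e^{-m}$. Let $J$ consist of $n$ of them, and let $F:=\{x_i,y_i:i\in J\}$. As $\epsilon\to0$, we have $m\to\infty$ and $\log\#F\sim\log n\sim mt$.

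By disjointness of the disks, $x_i$ and $y_i$ are each other's nearest neighbours in $F$. The inequality between geometric and arithmetic means gives $e^{-sG(F)}\le\frac1n\sum_{i\in J}r_i^s\le\frac1n$, so $G(F)\ge(\log n)/s$. By \eqref{E:weakqs}, $\delta_{g(F)}\ge\rho_i/C$ at both $g(x_i)$ and $g(y_i)$, so $G(g(F))\le m+1+\log C$. Now let $\epsilon\to0$.
\end{proof}

\section{Holomorphic motions and quasisymmetry}\label{S:motions}

We use Schottky's theorem in the form given by Ahlfors \cite{Ah38}: a holomorphic function $\psi:\DD\to\CC\setminus\{0,1\}$ satisfies
\begin{equation}\label{E:Schottky}
\log^+|\psi(\lambda)|\le\frac{1+|\lambda|}{1-|\lambda|}\bigl(7+\log^+|\psi(0)|\bigr).
\end{equation}
Its application to motions goes back to \cite{MSS83}. Fix a holomorphic motion of $E$ over $X$.

\begin{lemma}\label{L:qs}
Let $Z\subset X$ be compact, let $\lambda,\zeta\in Z$, and let $g:=f_\zeta\circ f_\lambda^{-1}$.
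\begin{enumerate}[\normalfont(i)]
\item The map $g$ satisfies \eqref{E:weakqs} on $E_\lambda$, with $C$ depending only on $Z$.
\item If $E_\lambda$ is bounded, then $\sup_{\zeta\in Z}\diam E_\zeta<\infty$ and $g$ is uniformly continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying \eqref{E:Schottky} on complex lines in a finite chain of coordinate balls, we find $C_Z$ such that $\log^+|\psi(\zeta)|\le C_Z(1+\log^+|\psi(\lambda)|)$ for all holomorphic $\psi:X\to\CC\setminus\{0,1\}$ and all $\lambda,\zeta\in Z$. For distinct $a,b,c\in E$, the function $\lambda\mapsto(f_\lambda(a)-f_\lambda(b))/(f_\lambda(a)-f_\lambda(c))$ omits $0$ and $1$. Hence
\begin{equation}\label{E:qs}
\log^+\frac{|g(x)-g(y)|}{|g(x)-g(z)|}\le C_Z\Bigl(1+\log^+\frac{|x-y|}{|x-z|}\Bigr)\qquad(x,y,z\in E_\lambda,\ x\ne z).
\end{equation}
This gives (i). Fixing $x,z$ and varying $y$ gives the bound on diameters. Finally, we may assume that $E_\lambda$ has two distinct points. For each $x$, one of them, $z$, is at distance at least a fixed constant from $x$. By \eqref{E:qs} for $g^{-1}$, the ratio $|g(x)-g(z)|/|g(x)-g(y)|$ tends to infinity uniformly as $|x-y|\to0$. Since $E_\zeta$ is bounded, $g$ is uniformly continuous.
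\end{proof}

The next lemma is the reason for using $G$ rather than $S$. Averages of logarithms play a similar role in \cite{As94,EH95}.

\begin{lemma}\label{L:key}
For every finite $F\subset E$ with $\#F\ge2$, there are pluriharmonic functions $h_F,h_F^*$ on $X$ such that
\[
G(f_\lambda(F))=h_F(\lambda)+O(1),\qquad G^*(f_\lambda(F))=h^*_F(\lambda)+O(1),
\]
where the errors are bounded on each compact subset of $X$, independently of~$F$.
\end{lemma}

\begin{proof}
For $z\in F$, let $z'$ be a nearest neighbour of $z$ in $F$. Choose $a,b\in F$ with $|a-b|=\diam F$. By Lemma~\ref{L:qs}(i), for $\lambda$ in a given compact set,
\begin{gather*}
\delta_{f_\lambda(F)}(f_\lambda(z))\le|f_\lambda(z)-f_\lambda(z')|\le C\delta_{f_\lambda(F)}(f_\lambda(z)),\\
|f_\lambda(a)-f_\lambda(b)|\le\diam f_\lambda(F)\le2C|f_\lambda(a)-f_\lambda(b)|.
\end{gather*}
So we may take $h_F(\lambda)$ to be the mean over $z\in F$ of $-\log|f_\lambda(z)-f_\lambda(z')|$, and $h_F^*(\lambda):=h_F(\lambda)+\log|f_\lambda(a)-f_\lambda(b)|$.
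\end{proof}

\section{Inf-harmonic functions}\label{S:inf}

Let $\cP$ consist of the non-negative pluriharmonic functions on $X$ and the constant $\infty$. We recall Harnack's principle: if $h_j$ are pluriharmonic and $\liminf_j\inf_Zh_j\ge0$ for each compact $Z\subset X$, then a subsequence converges locally uniformly to an element of $\cP$. In particular, $\cP$ is a compact metrizable space under locally uniform convergence of $[0,\infty]$-valued functions.

\begin{lemma}\label{L:twopoint}
Let $u,v:X\to[0,\infty]$.
\begin{enumerate}[\normalfont(i)]
\item The function $v$ is inf-harmonic if and only if, for each $\zeta\in X$, there is $h\in\cP$ with $h\ge v$ and $h(\zeta)=v(\zeta)$.
\item We have $u\succeq v$ if and only if, for all $\zeta,\lambda\in X$, there is $h\in\cP$ with
\begin{equation}\label{E:twopoint}
h\ge v,\qquad h(\zeta)\le u(\zeta),\qquad h(\lambda)\ge u(\lambda).
\end{equation}
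\item If $u\succeq v$, and in particular if $u$ is inf-harmonic, then either $u\equiv\infty$ or $u$ is finite and continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the compactness of $\cP$.

(ii) Suppose that $u\succeq v$. Choose inf-harmonic $w_j$ with $v\le w_j\le u$ and $w_j(\lambda)\to u(\lambda)$, and then $h_j\in\cP$ with $h_j\ge w_j$ and $h_j(\zeta)=w_j(\zeta)$. Any limit point of $(h_j)$ satisfies \eqref{E:twopoint}. Conversely, let $h_{\zeta,\lambda}$ satisfy \eqref{E:twopoint}. Then $w_\lambda:=\inf_\zeta h_{\zeta,\lambda}$ is inf-harmonic, with $v\le w_\lambda\le u$ and $w_\lambda(\lambda)=u(\lambda)$. So $u=\sup_\lambda w_\lambda$.

(iii) By \eqref{E:twopoint}, $u$ inherits every Harnack inequality $h(\lambda)\le\tau h(\zeta)$ that holds throughout $\cP$.
\end{proof}

\begin{lemma}\label{L:Harnack}
If $X$ is simply connected, then $u:X\to[1/2,\infty]$ satisfies $u\succeq1/2$ if and only if it satisfies condition {\normalfont(iv)} of Theorem~\ref{T:Hausdorff}.
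\end{lemma}

\begin{proof}
A positive pluriharmonic function $h$ on $X$ has the form $h=h(\zeta)\Re\frac{1+\psi}{1-\psi}$, where $\psi:X\to\DD$ is holomorphic and $\psi(\zeta)=0$. Hence $h(\lambda)\le e^{c_X(\lambda,\zeta)}h(\zeta)$. By Montel's theorem and a rotation of $\psi$, equality holds for some $h_0$ with $h_0(\zeta)=1$. If $u\succeq1/2$, apply the inequality to $h-1/2$, with $h$ as in \eqref{E:twopoint}. Conversely, if (iv) holds, then $h=\frac12+(u(\zeta)-\frac12)h_0$ satisfies \eqref{E:twopoint} with $v=1/2$.
\end{proof}

\section{Proof of Theorems~\ref{T:necessary} and~\ref{T:Assouad}(i)}\label{S:necessary}

We may assume that $E$ is infinite. The following lemma produces all the pluriharmonic functions that we need.

\begin{lemma}\label{L:limit}
Let $F_j\subset E$ be finite sets with $n_j:=\#F_j\to\infty$. Along a subsequence, $G^*(f_\lambda(F_j))/\log n_j$ converges on $X$ to some $h\in\cP$ with $h\ge u_A$. If $E$ is bounded, then, along a subsequence, $G(f_\lambda(F_j))/\log n_j$ converges on $X$ to some $h\in\cP$ with $h\ge u_M$.
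\end{lemma}

\begin{proof}
We have $G^*\ge0$. If $E$ is bounded, then $G(f_\lambda(F_j))\ge-\log\diam E_\lambda$, which is locally bounded below by Lemma~\ref{L:qs}(ii). So convergence follows from Lemma~\ref{L:key} and Harnack's principle. The lower bounds for $h$ follow from Proposition~\ref{P:finite}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:necessary}(ii) and \ref{T:Assouad}(i)]
Let $E$ be bounded and fix $\zeta\in X$. For each $n$, choose an $n$-point set $F_n\subset E$ with $G(f_\zeta(F_n))\le G_n(E_\zeta)+1$. Apply Lemma~\ref{L:limit} along a sequence of $n$ for which $G_n(E_\zeta)/\log n\to u_M(\zeta)$. This gives $h\ge u_M$ with $h(\zeta)=u_M(\zeta)$, so $u_M$ is inf-harmonic. The same argument with $G^*$ shows that $u_A$ is inf-harmonic, whether or not $E$ is bounded.

Now let $\lambda\in X$. Keep the same sets $F_n$, but use a sequence of $n$ for which $G_n(E_\lambda)/\log n\to u_L(\lambda)$. The resulting $h\ge u_M$ satisfies $h(\lambda)\ge u_L(\lambda)$ and
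\[
h(\zeta)\le\limsup_{n\to\infty}\frac{G_n(E_\zeta)}{\log n}=u_L(\zeta).
\]
By Lemma~\ref{L:twopoint}, $u_L\succeq u_M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:necessary}(i)]
Fix $\zeta,\lambda\in X$. For a bounded subset $B$ of $E$, let $u_H^B,u_M^B$ be the functions associated with the restricted motion. We claim that there is $h\in\cP$ with
\begin{equation}\label{E:bounded}
h\ge u^B_M,\qquad h(\zeta)\le u^B_H(\zeta),\qquad h(\lambda)\ge u^B_H(\lambda).
\end{equation}
If $u_H^B(\zeta)=\infty$, take $h=\infty$. Otherwise, let $s>\dim_Hf_\lambda(B)$ and $0<t<\dim_Hf_\zeta(B)$. By Lemma~\ref{L:qs}, Proposition~\ref{P:Hausdorff} applies to $f_\zeta\circ f_\lambda^{-1}$ on $f_\lambda(B)$. Lemma~\ref{L:limit} then yields $h\ge u_M^B$ with $h(\lambda)\ge1/s$ and $h(\zeta)\le1/t$. The claim follows by compactness of $\cP$, on letting $s$ and $t$ tend to the two dimensions.

For a countable cover $\cC$ of $E$ by bounded subsets, put $v_\cC:=\inf_{B\in\cC}u_M^B$. This function is inf-harmonic. Both $f_\lambda$ and its inverse preserve boundedness, by Lemma~\ref{L:qs}(ii), so \eqref{E:Tricot} gives $u_P=\sup_\cC v_\cC$. Consider the closed subsets
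\begin{align*}
\cP_\cC&:=\{h\in\cP:h\ge v_\cC,\ h(\zeta)\le u_P(\zeta)\},\\
\cP'_\cC&:=\{h\in\cP:h\ge v_\cC,\ h(\zeta)\le u_H(\zeta),\ h(\lambda)\ge u_H(\lambda)\}
\end{align*}
of $\cP$. The first is non-empty by Lemma~\ref{L:twopoint}(i). For the second, countable stability gives $B_j\in\cC$ with $u_H^{B_j}(\zeta)\to u_H(\zeta)$. As $u_H^{B_j}(\lambda)\ge u_H(\lambda)$, any limit point of the corresponding functions in \eqref{E:bounded} lies in $\cP'_\cC$.

Refining $\cC$ increases $v_\cC$, and finitely many covers have a common refinement. By compactness, $\bigcap_\cC\cP_\cC$ and $\bigcap_\cC\cP'_\cC$ are therefore non-empty. Their elements majorize $u_P$, and Lemma~\ref{L:twopoint} finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{T:converse} and~\ref{T:Hausdorff}}\label{S:converse}

The construction builds on three earlier ideas. Many small copies of a set with a common holomorphic ratio were used by Astala \cite{As94}. Unions of such examples, to produce an infimum, appear in \cite[\S8]{FRY23}. Long blocks of different ratios, to produce a maximum, appear in \cite{RY26}; see \cite{MSU13} for related non-autonomous Julia sets. We combine these using Lemma~\ref{L:twopoint}, with one schedule of blocks common to all the pieces.

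\subsection{Moran sets}
Fix integers $m_k\ge2$ and constants $b,h_{\min}$ in one of two ways:
\begin{enumerate}[(I)]
\item $m_k=k+1$, $b=1/4$, $h_{\min}=1/2$;
\item $m_k=m$ for all $k$, $b=1$, $h_{\min}=1/2+\log2/\log m$.
\end{enumerate}
Setting (I) suffices for Theorem~\ref{T:converse}, and (II) is needed in \S\ref{S:Assouad}. Put $T_k:=\sum_{j\le k}\log m_j^2$. In both settings, $T_k\ge k$, $T_{k+1}/T_k\to1$ and $k\log b=o(T_k)$.

Let $\mathbf h=(h_k)_{k\ge1}$ be a sequence of pluriharmonic functions with $h_k\ge h_{\min}$. As $X$ is simply connected, $h_k=\Re\phi_k$ with $\phi_k$ holomorphic. Put
\[
a_k:=b\,m_k^{-2\phi_k},\qquad r_k:=|a_1\cdots a_k|,\qquad \bar h_k:=\frac1{T_k}\sum_{j\le k}h_j\log m_j^2,
\]
with $r_0=1$. Then $|a_k|\le1/(4m_k)$ and
\begin{equation}\label{E:rk}
\log(1/r_k)=T_k\bar h_k+k\log(1/b).
\end{equation}
Let $\Gamma_k:=\{(x+iy)/m_k:x,y\in\{0,\dots,m_k-1\}\}$. For $\omega\in\prod_k\Gamma_k$, the function
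\[
\pi_\omega(\lambda):=\sum_{k\ge1}\omega_k\,a_1(\lambda)\cdots a_{k-1}(\lambda)
\]
is holomorphic, with $|\pi_\omega|\le2$. Let $\Pi_\lambda(\mathbf h)$ be the compact set of all values $\pi_\omega(\lambda)$. Let $\Pi_\lambda(\mathbf h,k)$ be the finite subset given by those $\omega$ that vanish after position $k$.

Fixing $\omega_1,\dots,\omega_k$ divides $\Pi_\lambda(\mathbf h)$ into $e^{T_k}$ \emph{cylinders} of level $k$. Each has diameter at most $\sqrt2\sum_{j\ge k}r_j\le2r_k$. If $\omega,\omega'$ first differ at position $j$, then $|\pi_\omega-\pi_{\omega'}|\ge r_{j-1}/m_j-2r_j\ge2r_j$. So distinct cylinders of level $k$ are at least $2r_k$ apart, and distinct $\omega$ give distinct points for every $\lambda$.

The following formulas are of a standard type (compare \cite{FWW97,RY26}).

\begin{lemma}\label{L:Moran}
We have
\[
\frac1{\dim_H\Pi_\lambda(\mathbf h)}=\limsup_{k\to\infty}\bar h_k(\lambda),\qquad
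\frac1{\dim_P\Pi_\lambda(\mathbf h)}=\liminf_{k\to\infty}\bar h_k(\lambda).
\]
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be the lower and upper limits of $T_k/\log(1/r_k)$. By \eqref{E:rk}, we must show that the two dimensions are $\alpha$ and $\beta$. The covers by cylinders give $\dim_H\le\alpha$ and, since $T_{k+1}/T_k\to1$, also $\dim_P\le\udim\le\beta$.

Let $\mu$ be the probability measure giving mass $e^{-T_k}$ to each cylinder of level $k$, and let $0<s<\alpha$. A set of diameter $r\in[2r_{k+1},2r_k)$ meets at most one such cylinder. For large $k$, its measure is thus at most $e^{-T_k}\le r_{k+1}^s\le r^s$. The mass distribution principle gives $\dim_H\ge\alpha$. Finally, a subset of outer measure $c>0$ meets at least $ce^{T_k}$ cylinders of level $k$, so its upper Minkowski dimension is at least $\beta$. By \eqref{E:Tricot}, $\dim_P\ge\beta$.
\end{proof}

\subsection{The schedule}
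Fix a dense sequence $(\lambda_p)_{p\ge1}$ in $X$. Fix integers $0=k_0<k_1<\cdots$ with $T_{k_\ell}\ge\ell^2T_{k_{\ell-1}}$, and a sequence $q(\ell)$ that takes each of the values $0,1,2,\dots$ infinitely often.

\begin{lemma}\label{L:schedule}
Let $v\ge h_{\min}$ be a finite inf-harmonic function and let $u\succeq v$. There are sequences $\mathbf h^p=(h^p_k)_{k\ge1}$, $p\ge1$, of pluriharmonic functions $h^p_k\ge v$ such that:
\begin{enumerate}[\normalfont(a)]
\item $\liminf_k\bar h^p_k(\lambda_p)=v(\lambda_p)$ for each $p$;
\item $\limsup_k\bar h^p_k(\lambda_p)\le u(\lambda_p)$ for each $p$;
\item if $q\ge1$ and $t<u(\lambda_q)$, then $\inf_p\bar h^p_{k_\ell}(\lambda_q)\ge t$ for all large $\ell$ with $q(\ell)=q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:twopoint}, there are pluriharmonic functions $H_{p,0}\ge v$ with $H_{p,0}(\lambda_p)=v(\lambda_p)$. Suppose first that $u$ is finite. For $q\ge1$, the same lemma gives pluriharmonic $H_{p,q}\ge v$ with
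\[
H_{p,q}(\lambda_p)\le u(\lambda_p),\qquad H_{p,q}(\lambda_q)\ge u(\lambda_q).
\]
Put $h^p_k:=H_{p,q(\ell)}$ for $k_{\ell-1}<k\le k_\ell$. Then $v(\lambda_p)\le h_k^p(\lambda_p)\le u(\lambda_p)$ for all $k$, which gives (b). If $q(\ell)=0$, then $\bar h^p_{k_\ell}(\lambda_p)\le v(\lambda_p)+\ell^{-2}u(\lambda_p)$, which gives (a). Finally, $\bar h^p_{k_\ell}\ge(1-\ell^{-2})H_{p,q(\ell)}$, which gives (c).

If $u\equiv\infty$, then for $k_{\ell-1}<k\le k_\ell$ put $h^p_k:=H_{p,0}$ when $q(\ell)=0$, and $h_k^p:=H_{p,0}+\ell$ otherwise. Now (b) is vacuous, and (a) and (c) follow as before, the error in (a) being at most $1/\ell$.
\end{proof}

\subsection{Assembling the pieces}
For compact sets $B_n\subset\overline D(0,2)$, $n\ge1$, put
\[
\Sigma(B_n):=\{0\}\cup\bigcup_{n\ge1}2^{-n}(10+B_n).
\]
This set is compact and lies in the sector $|\arg z|<\pi/4$, apart from $0$. Its $n$th piece lies in the annulus $8\cdot2^{-n}\le|z|\le12\cdot2^{-n}$, and these annuli are disjoint. Define $p(n)$ by the condition that $n/2^{p(n)-1}$ is an odd integer. Thus $p(n)=p$ along an arithmetic progression of difference $2^p$.

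\begin{proof}[Proof of Theorem~\ref{T:converse}]
Necessity follows from Theorem~\ref{T:necessary} and the standard inequalities between dimensions. For sufficiency, work in either setting with $v_M\ge h_{\min}$, which is automatic in (I). Apply Lemma~\ref{L:schedule} to $(u,v)=(v_H,v_P)$ to get sequences $\mathbf h^p$, and to $(v_L,v_M)$ to get sequences $\mathbf g^p$. Put
\begin{equation}\label{E:set}
E_\lambda:=\Sigma\bigl(\Pi_\lambda(\mathbf h^n)\bigr)\ \cup\ \Bigl(-\Sigma\bigl(\Pi_\lambda(\mathbf g^{p(n)},n^2)\bigr)\Bigr).
\end{equation}
If $v_P\equiv\infty$, then $v_H\equiv\infty$, and we omit the first set. If $v_M\equiv\infty$, we take $E_\lambda=\{0\}$, and there is nothing to prove. The points of $E_\lambda$ are holomorphic functions of $\lambda$ that never collide, so we have a holomorphic motion of the compact set $E_{\lambda_0}$. By Theorem~\ref{T:necessary} and Lemma~\ref{L:twopoint}(iii), all eight functions in question are continuous. It therefore suffices to compare them at each point $\lambda_q$.

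The second set in \eqref{E:set} is countable. By countable stability and Lemma~\ref{L:Moran},
\[
u_H=\inf_p\limsup_k\bar h^p_k,\qquad u_P=\inf_p\liminf_k\bar h^p_k,
\]
both being $\infty$ if the first set is omitted. Properties (b) and (c) give $u_H(\lambda_q)=v_H(\lambda_q)$. Property (a) and the bound $h^p_k\ge v_P$ give $u_P(\lambda_q)=v_P(\lambda_q)$.

Next we bound the Minkowski dimensions from below. Given $k$, choose $n$ with $p(n)=q$ and $\sqrt k\le n\le\sqrt k+2^q$. The set $\Pi_\lambda(\mathbf g^q,n^2)$ meets every cylinder of level $k$. So $E_\lambda$ contains $e^{T_k}$ points at mutual distances at least $2^{-n}r_k$, where $r_k$ is formed from $\mathbf g^q$. Since $n=o(T_k)$, formula \eqref{E:rk} gives
\[
\frac{S_N(E_\lambda)}{\log N}\le\frac{T_k}{T_{k-1}}\bigl(\bar g^q_k(\lambda)+o(1)\bigr)\qquad(e^{T_{k-1}}<N\le e^{T_k}).
\]
Proposition~\ref{P:finite}, with (a) and (b), yields $u_M(\lambda_q)\le v_M(\lambda_q)$ and $u_L(\lambda_q)\le v_L(\lambda_q)$.

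For the opposite inequalities, fix $t>0$, and suppose that $k$ is such that
\begin{equation}\label{E:goodk}
\bar h^p_k(\lambda_q)\ge t\quad\text{and}\quad\bar g^p_k(\lambda_q)\ge t\qquad\text{for all }p.
\end{equation}
Put $r:=e^{-tT_k}$. By \eqref{E:rk}, each piece of $E_{\lambda_q}$ is covered by $e^{T_k}$ sets of diameter at most $r$. All but $O(T_k)$ of the pieces lie in $\overline D(0,r/2)$. Hence $N_r(E_{\lambda_q})=O(T_ke^{T_k})$.

If $t=v_M(\lambda_q)$, then \eqref{E:goodk} holds for all $k$, because $v_P\ge v_M$. As $T_{k+1}/T_k\to1$, we get $u_M(\lambda_q)\ge v_M(\lambda_q)$. If $t<v_L(\lambda_q)$, then \eqref{E:goodk} holds for infinitely many $k$, by (c) and because $v_H\ge v_L$. Hence $u_L(\lambda_q)\ge v_L(\lambda_q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Hausdorff}]
Clearly (iii) implies (i) and (ii). Each of these implies $u\succeq1/2$, by Theorem~\ref{T:necessary}, and so implies (iv), by Lemma~\ref{L:Harnack}. If (iv) holds, then $u\succeq1/2$, and Theorem~\ref{T:converse} with $v_H=v_L=u$ and $v_P=v_M=1/2$ gives (iii).
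\end{proof}

\begin{remark}
Some hypothesis on $X$ is needed in Theorem~\ref{T:converse}, as a standard example shows. Let $X$ be the quotient of $\{(z,w)\in\CC^2:\Im w>0\}$ by the translations through $(1,0)$, $(0,1)$ and $(i,\sqrt2)$. The level sets of $\Im w$ in $X$ are compact, so a holomorphic function on $X$ is independent of $z$, by Liouville's theorem. It then has periods $1$ and $\sqrt2$ in $w$, so it is constant. Thus every motion over $X$ is trivial, although $1/2+\Im w$ is pluriharmonic and non-constant.
\end{remark}

\section{Proof of Theorem~\ref{T:Assouad}(ii)}\label{S:Assouad}

If $v_A\equiv\infty$, take a single point. Otherwise, work in setting (II), with $m$ so large that $h_{\min}\le v_A$. If no quadruple is given, take all four functions to be $\infty$. Let $E_\lambda$ be as in \eqref{E:set}. For each $p$, choose a pluriharmonic $H_p\ge v_A$ with $H_p(\lambda_p)=v_A(\lambda_p)$, and let $\mathbf H^p$ be the constant sequence $(H_p,H_p,\dots)$. We adjoin to $E_\lambda$ the set
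\[
E'_\lambda:=i\,\Sigma\bigl(\Pi_\lambda(\mathbf H^{p(n)},\lfloor\sqrt n\rfloor)\bigr).
\]
The result is again a holomorphic motion of a compact set. The $n$th piece of $E'_\lambda$ has at most $m^{2\sqrt n}$ points, so $N_r(E'_\lambda)=r^{-o(1)}$. Hence the first four dimensions are unchanged.

For arbitrarily large $k$, the set $E'_\lambda$ contains a similar copy $F$ of $\Pi_\lambda(\mathbf H^p,k)$. It has $m^{2k}$ points, and $\diam F/\sep F\le m^{2kH_p(\lambda)}$. So $u_A(\lambda_p)\le v_A(\lambda_p)$ for all $p$, and $u_A\le v_A$ by continuity.

For the reverse inequality, fix $\lambda$ and put $s:=1/v_A(\lambda)$. Every ratio used in the construction satisfies $|a_k(\lambda)|^s\le m^{-2}$. Let $\Pi$ be one of our Moran sets, let $\diam B\le R$ and let $0<r\le R$. Let $j$ be the largest integer with $2r_j>R$, or $j=0$ if there is none. Then $\Pi\cap B$ lies in one cylinder of level $j$, and $2r_{j+1}\le R$. Let $k>j$ be least with $2r_k\le r$. If $k>j+2$, then $m^{2(k-j-2)}\le(r_{j+1}/r_{k-1})^s\le(R/r)^s$. So in all cases
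\begin{equation}\label{E:count}
N_r(\Pi\cap B)\le m^{2(k-j)}\le m^4(R/r)^s.
\end{equation}
This estimate is unchanged by similarities and by passing to subsets of $\Pi$.

Now consider any one of the three sets of the form $\Sigma$. The set $B$ meets at most one of its pieces with $2\cdot2^{-n}>R$, and \eqref{E:count} applies to that piece. The pieces with $24\cdot2^{-n}\le r$ lie in $\overline D(0,r/2)$. By \eqref{E:count}, each remaining piece is covered by $m^4(24\cdot2^{-n}/r)^s$ sets of diameter at most $r$. Summing over $2^{-n}\le R/2$, we obtain $N_r(\Sigma\cap B)\le C(R/r)^s$. Thus $u_A\ge v_A$.\qed

\section{Proof of Theorem~\ref{T:strict}}\label{S:strict}

The idea is as follows. If Astala's bound were nearly attained for large $K$, then the preimages of shrinking disks would be nearly round, and would split into several pieces almost without loss of area. A set of dimension less than $1$ does not allow this.

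Put $d:=\dim_AE$ and fix $s\in(d,1)$. Write $\theta(z):=\dist(z,E)$, and let $|\cdot|$ denote area. By the definition of $\dim_A$, there is a constant $C_0$ such that, for every Borel set $B$ with $\diam B\le R$,
\begin{equation}\label{E:sparse}
|\{z\in B:\theta(z)\le\rho\}|\le C_0R^s\rho^{2-s}\qquad(\rho>0).
\end{equation}
This condition is invariant under similarities. Until \S\ref{S:completion}, it is all that we use about $E$, and $C$ denotes constants depending only on $s$ and $C_0$. Putting $\Lambda_R:=\log^+(R/\theta)$, we deduce from \eqref{E:sparse} that
\begin{equation}\label{E:moments}
\int_B(\Lambda_R+\Lambda_R^2)e^{\Lambda_R/2}\le CR^2\qquad(\diam B\le R).
\end{equation}

\subsection{Packings by disks}
The first lemma rests on the fact that the radii in a non-trivial packing of full area have infinite sum; see \cite{We60}.

\begin{lemma}\label{L:disks}
Let $D_1,D_2,\dots$ be disjoint open disks in $\DD$, with radii $r_1\ge r_2\ge\dots\ge0$ satisfying $\sum_{r_j\le\rho}r_j^2\le C_1\rho^{2-s}$ for all $\rho>0$. Put $\alpha:=1-\sum_jr_j^2$. Then $\sum_{j\ge2}r_j^2\le C_2\alpha^{2-s}$, where $C_2$ depends only on $s$ and $C_1$.
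\end{lemma}

\begin{proof}
Put $\beta:=1-r_1$. Then $r_2\le\beta$, so $\sum_{j\ge2}r_j^2\le C_1\beta^{2-s}$. It suffices to bound $\beta$ by a constant times $\alpha$. We have $\alpha\ge\beta-C_1\beta^{2-s}\ge\beta/2$ if $\beta$ is less than some $\beta_0>0$. So we need only show that $\alpha$ is bounded away from $0$ when $\beta\ge\beta_0$.

Suppose not, and pass to a limit of such packings. As $r_j\le j^{-1/2}$, the hypothesis makes the tails of $\sum r_j^2$ uniformly small. The limit packing therefore has $\alpha=0$ and $r_1<1$, and still satisfies the hypothesis. Since $s<1$, it has $\sum_jr_j<\infty$. Thus almost every horizontal chord of $\DD$ meets only finitely many $D_j$, and is covered by them up to a null set. The endpoints of such a chord lie in $\bigcup_j\overline D_j$. This is impossible, since each $\overline D_j$ meets the unit circle in at most one point.
\end{proof}

\subsection{Shrinking families}

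\begin{definition}
For $t\ge0$, let $\cU_t$ be a finite collection of disjoint Jordan domains, each meeting $E$, and let $\Omega_t$ be their union. We call $(\cU_t)$ a \emph{shrinking family} if, whenever $t<t'$, each member of $\cU_{t'}$ lies in a member of $\cU_t$, and
\begin{equation}\label{E:flow}
\int_{U\setminus\Omega_{t'}}w\ \ge\ \frac1{4\pi}\int_t^{t'}\sum_{V\in\cU_\tau,\,V\subset U}\Bigl(\int_{\partial V}\sqrt w\,|dz|\Bigr)^2d\tau
\end{equation}
for all $U\in\cU_t$ and all Borel functions $w:\CC\to[0,\infty]$.
\end{definition}

Write $\per V$ for the length of $\partial V$, and put $\dfc V:=(\per V)^2/4\pi-|V|\ge0$. We call $V$ \emph{$\delta$-round} if $\dfc V\le\delta|V|$. We shall use Bonnesen's inequality \cite{Os79}: the inradius $r$ and circumradius $R$ of a Jordan domain $V$ satisfy $\pi(R-r)^2\le4\dfc V$.

Taking $w=1$ in \eqref{E:flow} and using $\dfc V\ge0$, we see that the decreasing function $\psi(\tau):=|U\cap\Omega_\tau|$ satisfies $\psi'\le-\psi$ almost everywhere. Hence
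\begin{equation}\label{E:area}
|U\cap\Omega_{t'}|\le e^{-(t'-t)}|U|\qquad(U\in\cU_t,\ t<t').
\end{equation}
The next lemma says that near-equality here prevents splitting.

\begin{lemma}\label{L:rigid}
Given $L\ge1$ and $\epsilon>0$, there is $\delta=\delta(L,\epsilon,s,C_0)\in(0,1)$ with the following property. Let $U\in\cU_t$ be a $\delta$-round member of a shrinking family, with $|U|=\pi$. If $B:=U\cap\Omega_{t+L}$ has area at least $(1-\delta)\pi e^{-L}$, then $|B\setminus W|\le\epsilon$ for some Borel set $W$ of diameter at most $5e^{-L/2}$.
\end{lemma}

\begin{proof}
Suppose that there is a sequence of counterexamples with $\delta\to0$, in which $E$ may vary subject to \eqref{E:sparse}. Limits below are along this sequence, whose index we suppress, and we pass to subsequences freely. We may assume that $t=0$ and $\cU_0=\{U\}$.

By \eqref{E:area}, $e^\tau|\Omega_\tau|\to\pi$ uniformly on $[0,L]$. So \eqref{E:flow} with $w=1$ gives
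\[
\int_0^L\sum_{V\in\cU_\tau}\dfc V\,d\tau\le\pi-|\Omega_L|-\int_0^L|\Omega_\tau|\,d\tau\to0.
\]
We may thus assume that $\sum_{V\in\cU_\tau}\dfc V\to0$ for almost every $\tau\in[0,L]$, and this also holds for $\tau=0$. Fix a small $\Delta\in(0,1/2)$. Choose such times $0=\tau_0<\dots<\tau_N\le L$ with $\Delta_k:=\tau_{k+1}-\tau_k\le\Delta$ and $L-\tau_N\le\Delta$. Put $V_0:=U$, and let $V_{k+1}$ be a member of $\cU_{\tau_{k+1}}$ of largest area inside $V_k$. We claim that
\begin{equation}\label{E:step}
\lim\frac{|V_{k+1}|}{|V_k|}\ge e^{-\Delta_k}(1-C\Delta_k^{2-s}).
\end{equation}

By induction, $|V_k|$ is bounded away from $0$. Let $W_1,W_2,\dots$ be the members of $\cU_{\tau_{k+1}}$ inside $V_k$, in order of decreasing area, padded with empty sets. The inequalities \eqref{E:area} for the members of $\cU_{\tau_k}$ add up to an asymptotic equality, so $\sum_j|W_j|/|V_k|\to e^{-\Delta_k}$. Apply a similarity so that $|V_k|=\pi$ and an inscribed disk of $V_k$ has centre $0$. By Bonnesen's inequality, the inscribed and circumscribed disks of $V_k$ converge to $\DD$. Those of $W_j$ converge to a disk $D_j\subset\DD$ of radius $r_j\ge0$, and the $D_j$ are disjoint.

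Each non-empty $W_j$ meets $E$, so by \eqref{E:sparse} those of diameter at most $\rho$ have total area at most $C\rho^{2-s}$. Also $|W_j|\le\pi/j$ and $\sup_j\dfc W_j\to0$. Hence, for each $\rho>0$, there is a $J$ such that eventually all $W_j$ with $j>J$ have diameter at most $\rho$. It follows that $\sum_jr_j^2=e^{-\Delta_k}$ and $\sum_{r_j\le\rho}r_j^2\le C\rho^{2-s}$. Lemma~\ref{L:disks} gives $r_1^2\ge e^{-\Delta_k}-C\Delta_k^{2-s}$, which proves \eqref{E:step}.

Multiplying over $k$, we get $\lim|V_N|\ge\pi e^{-\tau_N}(1-CL\Delta^{1-s})$. Since $B\subset\Omega_{\tau_N}$ and $|\Omega_{\tau_N}|\le\pi e^{-\tau_N}$, we eventually have $|B\setminus V_N|\le\epsilon$, provided that $\Delta$ was chosen small enough. Finally,
\[
\diam V_N\le\tfrac12\per V_N\le\pi e^{-\tau_N/2}+o(1)<5e^{-L/2}.
\]
Taking $W=V_N$, we reach a contradiction.
\end{proof}

We now convert this into a decay estimate for a weighted area.

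\begin{proposition}\label{P:decay}
Given $\eta\in(0,1/2)$, there are $\gamma\in(0,1/2)$ and $C_\eta$ with the following property. Put $\Psi(B):=\int_B\theta^{-\gamma}$ and $\kappa:=1-\gamma(\frac12+\eta)$. Then every shrinking family satisfies $\Psi(\Omega_t)\le C_\eta e^{-\kappa t}\Psi(\Omega_0)$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Let $L\ge1$, to be fixed at the end. Take $\delta$ from Lemma~\ref{L:rigid} with $\epsilon=e^{-2L}$, and let $\gamma$ be sufficiently small in terms of $L$ and $\delta$. The constants $C$ do not depend on $L,\delta,\gamma$.

\emph{Step 1: all domains.} Let $V$ be a Jordan domain meeting $E$, with $P:=\per V<\infty$. Then $\theta\le P$ on $\overline V$, so \eqref{E:moments} gives
\[
\Psi(V)\le P^{-\gamma}(|V|+C\gamma P^2),\qquad\Bigl(\int_{\partial V}\theta^{-\gamma/2}|dz|\Bigr)^2\ge P^{2-\gamma}.
\]
Therefore
\begin{equation}\label{E:weighted}
\frac1{4\pi}\Bigl(\int_{\partial V}\theta^{-\gamma/2}|dz|\Bigr)^2\ge
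\begin{cases}(1-C\gamma)\Psi(V)&\text{always},\\(1+\delta-C\gamma)\Psi(V)&\text{if $V$ is not $\delta$-round}.\end{cases}
\end{equation}
This is trivially true if $P=\infty$. As in \eqref{E:area}, it follows from \eqref{E:flow} with $w=\theta^{-\gamma}$ that
\begin{equation}\label{E:crude}
\Psi(U\cap\Omega_{t'})\le e^{-(1-C\gamma)(t'-t)}\Psi(U)\qquad(U\in\cU_t,\ t<t').
\end{equation}

\emph{Step 2: round domains.} Let $U\in\cU_t$ be $\delta$-round and put $B:=U\cap\Omega_{t+L}$. We claim that
\begin{equation}\label{E:round}
\Psi(B)\le e^{-L}\bigl(1+\gamma(L/2+C)\bigr)\Psi(U).
\end{equation}
By scaling, assume that $|U|=\pi$. Then $\diam U\le5$, so $5^\gamma\Psi(U)\ge\pi$, and \eqref{E:moments} gives
\[
5^\gamma\Psi(B)\le|B|+\gamma\int_B\Lambda_5+C\gamma^2.
\]
If $|B|<(1-\delta)\pi e^{-L}$, then the right-hand side is at most $\pi e^{-L}$ for small $\gamma$, and \eqref{E:round} holds. Otherwise, take $W$ from Lemma~\ref{L:rigid}. By Cauchy--Schwarz and \eqref{E:moments}, $\int_{B\setminus W}\Lambda_5\le Ce^{-L}$. Also $\Lambda_5\le L/2+\Lambda_R$ with $R=5e^{-L/2}$, so $\int_{B\cap W}\Lambda_5\le|B|L/2+Ce^{-L}$. As $|B|\le\pi e^{-L}$, we obtain \eqref{E:round} once $\gamma\le e^{-L}$.

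\emph{Step 3: iteration.} We claim that, for all $t\ge0$,
\begin{equation}\label{E:iterate}
\Psi(\Omega_{t+L+1})\le e^{-(L+1)+\gamma(L/2+C)}\Psi(\Omega_t).
\end{equation}
Suppose first that, for every $\tau\in[t,t+1]$, the members of $\cU_\tau$ that are not $\delta$-round carry at least the fraction $1/L$ of $\Psi(\Omega_\tau)$. By \eqref{E:flow} and \eqref{E:weighted}, $\Psi(\Omega_\tau)$ decays on this interval at exponential rate at least $1+\delta/L-C\gamma$. Together with \eqref{E:crude}, this gives \eqref{E:iterate} for small $\gamma$.

Otherwise, the fraction is less than $1/L$ for some $\tau\in[t,t+1]$. Applying \eqref{E:round} to the round members of $\cU_\tau$ and \eqref{E:crude} to the others, we get
\[
\Psi(\Omega_{\tau+L})\le e^{-L}\Bigl(1+\gamma(L/2+C)+\frac{e^{C\gamma L}-1}L\Bigr)\Psi(\Omega_\tau).
\]
The last fraction is at most $2C\gamma$ for small $\gamma$. By \eqref{E:crude}, the rest of $[t,t+L+1]$ contributes a factor $e^{-1+C\gamma}$. This proves \eqref{E:iterate}.

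Now fix $L$ so that the constant in \eqref{E:iterate} is at most $\eta L$. Iterating \eqref{E:iterate} gives the result, with $C_\eta=e^{L+1}$.
\end{proof}

\subsection{Completion of the proof}\label{S:completion}
Fix $\eta>0$ with $\frac12+\eta<\frac1{2-d}$, and take $\gamma,\kappa,\Psi$ from Proposition~\ref{P:decay}. Note that $1/2<\kappa<1$. From now on $C$ may depend on $\eta$ too, but not on $K$ or on the parameter $T$ below.

Let $f:\CC\to\CC$ be $K$-quasiconformal. It is the map $f_k$, $k=(K-1)/(K+1)$, of a holomorphic motion of $\CC$ over $\DD$ \cite[Theorem~12.5.3]{AIM09}. So \eqref{E:Schottky} gives
\[
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le e^{7K}\max\Bigl\{1,\frac{|x-y|}{|x-z|}\Bigr\}^K\qquad(x\ne z).
\]
Put $\ell(x,r):=\max_{|z-x|\le r}|f(z)-f(x)|$. It follows that
\begin{gather}
f(D(y,r))\supset D\bigl(f(y),e^{-7K}\ell(y,r)\bigr),\label{E:inner}\\
\ell(x,r)\le2\ell(y,2r)\le e^{9K}\ell(y,r)\qquad(|x-y|\le r).\label{E:compare}
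\end{gather}

\begin{lemma}\label{L:window}
Let $T\ge1$ and $K\ge81e^{4T}$. Let $F$ be a non-empty subset of $E\cap\overline D(x,r)$ whose mutual distances are at least $r':=re^{-T}$. Then
\[
\sum_{y\in F}\Bigl(\frac{\ell(x,r)}{\ell(y,r')}\Bigr)^{2\kappa/K}\le CTe^{(2-\gamma)T}.
\]
\end{lemma}

\begin{proof}
By comparing areas, $n:=\#F\le9e^{2T}$, so $n^2\le K$. We construct a shrinking family. Call $\rho>0$ \emph{good} if no distance between points of $f(F)$ lies in $(\rho/4,4\rho)$. The other radii form a set of measure at most $n^2\log16\le3K$ with respect to $d\rho/\rho$.

For good $\rho$, being within $\rho/4$ is an equivalence relation on $f(F)$. Take the disks of radius $\rho$ centred at the first point of each class, in a fixed ordering. They are disjoint, and their union contains $D(f(y),\rho/2)$ for every $y\in F$. If $\rho'<\rho$ are both good, then either the classes agree or $\rho'\le\rho/16$. In either case, each closed disk for $\rho'$ lies in an open disk for $\rho$.

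Put $\rho_0:=e^{-16K}\ell(x,r)$. For $t\ge0$, let $\rho(t)$ be the largest good radius $\rho\le\rho_0$ such that the good part of $[\rho,\rho_0]$ has measure $Kt/2$. Let $\cU_t$ consist of the images under $g:=f^{-1}$ of the disks for $\rho(t)$. By \eqref{E:inner} and \eqref{E:compare}, $\Omega_0\subset D(x,2r)$.

Inequality \eqref{E:flow} is the usual length--area estimate. Indeed, $|Dg|^2\le KJ_g$, and $g$ is absolutely continuous on almost every circle with a given centre. For such a circle $\Gamma$, of radius $\rho$, the Cauchy--Schwarz inequality gives
\[
\Bigl(\int_{g(\Gamma)}\sqrt w\,|dz|\Bigr)^2\le2\pi\rho K\int_\Gamma(w\circ g)\,J_g\,|dz|.
\]
Our circles are pairwise disjoint, and $|d\rho|/\rho=K\,dt/2$. Dividing by $2\pi\rho K$ and integrating in $\rho$, we obtain \eqref{E:flow}.

Define $t_y$ by $e^{Kt_y/2}=\ell(x,r)/\ell(y,r')$. We have $\rho(t)\ge\ell(x,r)e^{-Kt/2-19K}$. So, if $0\le t\le t_y-40$, then $\rho(t)/2>\ell(y,r')$, and hence $D(y,r')\subset\Omega_t$. The disks $D(y,r'/2)$, $y\in F$, are disjoint and lie in $D(x,2r)$, and each has $\Psi$-measure at least $\frac\pi4(r')^{2-\gamma}$. Also $\Psi(D(x,2r))\le Cr^{2-\gamma}$, by \eqref{E:moments}. Thus $n\le Ce^{(2-\gamma)T}$, and Proposition~\ref{P:decay} gives
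\[
\nu(t):=\#\{y\in F:t_y\ge t\}\le Ce^{(2-\gamma)T-\kappa t}\qquad(t\ge0).
\]
In particular, $\nu(t)=0$ for $t>CT$. The lemma now follows from
\[
\sum_{y\in F}e^{\kappa t_y}\le n+\int_0^\infty\kappa e^{\kappa t}\nu(t)\,dt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:strict}]
Let $T\ge1$ and $K\ge81e^{4T}$. By Proposition~\ref{P:finite}, there is a sequence of finite sets $F\subset E$ with $n:=\#F\to\infty$ and $S^*(F)/\log n\to1/d$. For such a set, put $r_k:=e^{-kT}\diam F$, and let $N$ be least with $r_N<\sep F$. Thus $NT\le S^*(F)+T$.

We divide $F$ into cells, each cell of level $k$ lying within $r_k$ of one of its points, called its centre. At level $0$ the only cell is $F$, with any centre $x_0$. In a cell of level $k$, choose a maximal subset with mutual distances at least $r_{k+1}$. Use its points as new centres, assigning each point of the cell to a nearest one. The cells of level $N$ are singletons. Applying Lemma~\ref{L:window} in every cell, we obtain
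\[
\sum_{y\in F}\Bigl(\frac{\ell(x_0,r_0)}{\ell(y,r_N)}\Bigr)^{2\kappa/K}\le\bigl(CTe^{(2-\gamma)T}\bigr)^N.
\]
Now $\diam f(F)\le2\ell(x_0,r_0)$, and $\delta_{f(F)}(f(y))\ge e^{-7K}\ell(y,r_N)$ by \eqref{E:inner}. So Jensen's inequality gives
\[
\log n+\frac{2\kappa}K\bigl(G^*(f(F))-8K\bigr)\le NT(2-\gamma+\epsilon_T),\qquad\epsilon_T:=\frac{\log(CT)}T.
\]
Divide by $\log n$ and let $n\to\infty$. By Proposition~\ref{P:finite},
\[
1+\frac{2\kappa}{K\dim_Af(E)}\le\frac{2-\gamma+\epsilon_T}d,
\]
that is,
\[
\frac1{\dim_Af(E)}\le K\Bigl(\frac1d-\frac12\Bigr)\cdot\frac{1-(\gamma-\epsilon_T)/(2-d)}{1-\gamma(\frac12+\eta)}.
\]
By the choice of $\eta$, the last factor is less than $1$ when $T$ is large. Fix such a $T$, call this factor $1-c$, and put $K_0:=81e^{4T}$.
\end{proof}

\section{An open problem}\label{S:open}

Theorem~\ref{T:converse} settles the problem for the Hausdorff, packing and Minkowski dimensions. For the Assouad dimension our description is complete only when the dimension is bounded away from $2$. By Theorem~\ref{T:Assouad} and Corollary~\ref{C:strict}, the functions $u_A$ on $\DD$ form a proper subclass of the inf-harmonic functions $v\ge1/2$, and this subclass contains $v+\epsilon$ for every such $v$ and every $\epsilon>0$. We have not determined it exactly.

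\begin{question}
Which inf-harmonic functions $v$ on $\DD$ with $\inf v=1/2$ occur as $u_A$? In particular, does $v=\frac12+\omega$ occur, where $\omega$ is the harmonic measure of a semicircle?
\end{question}

\end{document}
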